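# Beyond the Sphere-Packing Bound: Random Codes Are Optimal to All Orders on the Gaussian Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest error probability of block codes on the additive white Gaussian noise channel, at all rates above the critical rate, to within a factor $1+O(e^{-n^a})$, where $n$ is the blocklength and $a>0$. It is the average error probability of Shannon's random spherical code. Consequently, the optimal error probability at a fixed rate and the logarithm of the optimal code size at a fixed error probability have complete asymptotic expansions. Every coefficient is that of random coding.

## I. Introduction

How small can the error probability of a code of given length and size be? One may look for bounds that can be evaluated at each length, or for expansions as the length grows. We take the second route and ask for the entire expansion. Most earlier work concerns one of two regimes.

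(i) *Fixed rate.* Above the critical rate the error exponent is classical, and the question is the pre-factor. For constant composition codes on discrete memoryless channels, Altuğ and Wagner [1] proved a lower bound whose pre-factor is essentially $n^{-(1+\rho)/2}$, where $-\rho$ is the slope of the exponent. Matching orders for random codes appear in [2], [3], and refined converses for other channels in [4]. For the Gaussian channel, Shannon's cone-packing and random coding bounds [5] differ by a constant factor.

(ii) *Fixed error probability.* The logarithm of the optimal code size is known up to $O(1)$ for the Gaussian channel [6], [7] and for regular discrete channels [8]. For the Gaussian channel the bounds on the constant term were sharpened in [9]. Taricco [10] recently brought them to within Euler's constant of each other. He also cites a draft that lowers the equal-energy converse by $0.0529$ nats.

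These gaps cannot be closed by evaluating the two classical bounds more carefully, because the bounds really differ. One has to know whether the decoding regions of a well-designed code can fit together better than those of a random code.

We show that on the Gaussian channel they cannot, at any order of approximation. Above the critical rate, an optimal code has at most a fraction $e^{-n^a}$ more codewords than the random spherical code with the same error probability. The random coding error probability is a one-dimensional integral. The asymptotics of optimal codes therefore become as explicit as the Bahadur–Ranga Rao asymptotics of i.i.d. sums, which served as the model for [1].

The proof rests on a lower bound for the area left uncovered by exponentially many spherical caps. Partial coverings were studied by Erdős, Few and Rogers [11]. Hoehner and Kur [12] showed that random caps are optimal to leading order among antipodal families of subexponential size. For at most $n+1$ codewords the regular simplex is now known to be optimal [13], [14]. Cohn and de Courcy-Ireland [15] proved the leading-order optimality of random lattices for certain pair energies. We use none of these results.

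Our theorems are for the Gaussian channel, and we do not settle the corresponding question for discrete channels. The exponent $a$ that we obtain is small, so the results are purely asymptotic.

## II. Notation, Definitions and Main Result

### A. Notation

Logarithms are natural, and $Q$ is the standard Gaussian tail function. The unit sphere in $\mathbb R^n$ carries the uniform probability measure $\sigma$. For functions on the sphere, $\mathrm E$ is the integral with respect to $\sigma$, and $\mathrm E[X;\mathcal A]=\mathrm E[X\mathbb 1_{\mathcal A}]$. For a unit vector $x$ put
$$\Omega(t)=\sigma\{y:\langle x,y\rangle\ge t\},\qquad \omega(t)=-\Omega'(t)\propto(1-t^2)^{(n-3)/2}.$$
The letters $c,C$ denote positive constants that may change from line to line. They do not depend on $n$ or on the code.

### B. Definitions

The channel adds a standard Gaussian vector $Z\in\mathbb R^n$ to its input. Fix $P>0$. Let $\varepsilon_n^*(M)$ be the least average error probability of $M$ codewords of energy $nP$. Let $\varepsilon_n^{\le}(M)$ be the same quantity for energies at most $nP$.

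Let $\Theta$ be the angle between an input of energy $nP$ and its output. Independent uniformly distributed codewords of energy $nP$ have average error probability [5]
$$\bar\varepsilon_n(M)=1-\mathrm E\big[(1-\Omega(\cos\Theta))^{M-1}\big].$$
As a function of real $M\ge1$ this is increasing and concave, and it vanishes at $1$. Define
$$u(t)=\frac{t\sqrt P+\sqrt{Pt^2+4}}2,\qquad \rho(t)=\sqrt P\,u(t)\frac{1-t^2}{t}-1,\qquad t_R=\sqrt{1-e^{-2R}}.$$
The function $\rho$ decreases on $(0,1)$. The value $\rho(t_R)$ is $1$ at the critical rate $R_{\rm cr}$ and $0$ at the capacity $\mathsf C=\frac12\log(1+P)$. For $R<\mathsf C$ the sphere-packing exponent is $E(t_R)$, where
$$E(t)=\tfrac P2-\tfrac12\sqrt P\,t\,u(t)-\log\big(u(t)\sqrt{1-t^2}\big).$$
Its slope in $R$ is $-\rho(t_R)$. The dispersion is $\mathsf V=P(P+2)/(2(1+P)^2)$.

### C. Main Result

**Theorem 1.** *Let $R_{\rm cr}<R_1<R_2<\infty$. There is $a>0$ such that, with $\delta_n=\exp(-n^a)$, for all large $n$ and all integers $M$ with $R_1\le\frac1n\log M\le R_2$,*
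$$0\le\bar\varepsilon_n(M)-\varepsilon_n^*(M)\le\delta_n\min\{\bar\varepsilon_n(M),\,1-\bar\varepsilon_n(M)\}$$
*and*
$$\varepsilon_n^*(M)\ge\bar\varepsilon_n\big((1-\delta_n)M\big).$$

**Theorem 2** (Maximal power). *Suppose that $M=\lceil e^{nR}\rceil$ with $R\in(R_{\rm cr},\mathsf C)$ fixed, or that $\log M=n\mathsf C+O(\sqrt n)$. Then for some $a>0$ and all large $n$,*
$$(1-e^{-n^a})\,\bar\varepsilon_n(M)\le\varepsilon_n^{\le}(M)\le\bar\varepsilon_n(M).$$

The following expansions hold under either energy constraint.

**Corollary 1.** *Fix $R\in(R_{\rm cr},\mathsf C)$ and write $t=t_R$, $u=u(t)$, $\rho=\rho(t)$. There are polynomials $p_1,p_2,\dots$ such that, for every $k$, the least error probability of $\lceil e^{nR}\rceil$ codewords is*
$$\frac{\Gamma(1-\rho)}{\rho}\sqrt{\frac2{1+u^2}}\;\frac{e^{-nE(t)}}{\big(2\pi nt^2(1-t^2)\big)^{(1+\rho)/2}}\Big(1+\sum_{j=1}^k\frac{p_j(\log n)}{n^j}+O(n^{-k-1/2})\Big).$$

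**Corollary 2.** *Fix $\varepsilon\in(0,1)$ and let $M^*$ be the largest size of a code with error probability at most $\varepsilon$. There are constants $b_0,b_1,\dots$ such that, for every $k$,*
$$\log M^*=n\mathsf C-\sqrt{n\mathsf V}\,Q^{-1}(\varepsilon)+\tfrac12\log n+\sum_{j=0}^kb_jn^{-j/2}+O(n^{-(k+1)/2}).$$

All the $p_j$ and $b_j$ are obtained by applying Laplace's method to $\bar\varepsilon_n$. In particular, the value computed for random codes in [10, Theorem 2 and (13)] gives
$$b_0=\frac{6+6P+4P^2+P^3}{6(1+P)^2(2+P)}Q^{-1}(\varepsilon)^2+\frac{P(5P+9)}{6(1+P)(2+P)}+\frac12\log\frac{2\pi P}{(1+P)^2}-\gamma_{\rm E},$$
where $\gamma_{\rm E}$ is Euler's constant. The corollaries are proved in Appendix D and Theorem 2 in Appendix E.

## III. Proof of Theorem 1

### A. Overview

The error probability of a code is a weighted integral, over cap radii, of the area left uncovered by caps around the codewords. This slicing is standard; see [16]. If the caps have total measure $\mu$, cone packing bounds the uncovered area below by $(1-\mu)_+$, whereas a random code leaves about $e^{-\mu}$. We show that no code improves on the second value in the weighted integral.

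Move a point away from one codeword, starting near the boundary of its cap. The other codewords that matter are of three kinds.

- Those unusually far from the first codeword would approach the moving point and overcrowd the sphere, so they hardly occur. This resembles Talagrand's positivity principle [17].
- Those unusually close to it recede. This has a favorable sign, as in Slepian's inequality [18].
- The remaining, neutral, codewords barely move.

We can therefore compare the boundary of the cap with a region further out, where the code looks like a continuous density. An interpolation of Chen–Stein type [19] and Jensen's inequality then produce $e^{-\mu}$.

This argument alone loses a power of $n$, because neutral codewords do move, even in a random code. Two steps remove the loss. First, we extrapolate the motion of the neutral codewords by polynomials of high degree. Second, we bound the remaining error by $n^{-c}$ times two quantities, $\Delta$ and $\kappa$, that measure the code's departure from randomness. The same two quantities also appear with a favorable sign, and they absorb the error.

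### B. Reduction to a covering problem

Let the codewords be $\sqrt{nP}\,x_m$ with $\|x_m\|=1$. Define $t_0$ by $M\Omega(t_0)=1$. Then $t_0=t_R+o(1)$ for $R=\frac1n\log M$, so $t_0$ stays in a compact subset of $(0,1)$.

The *depth* of $x$ at $y$ is $D(x,y)=n(t_0-\langle x,y\rangle)$. Write $D_b(y)=D(x_b,y)$ and
$$N_r(y)=\#\{b:D_b(y)\le r\},\qquad V_r=\sigma\{N_r=0\},\qquad \mu_r=M\Omega(t_0-r/n).$$
Then $\mu_r=\int_{-\infty}^r\lambda$, where $\lambda(D)=\frac Mn\omega(t_0-D/n)$ is log-concave. Put $\beta=(\log\lambda)'(0)\asymp1$. We have
$$\lambda(D)\le Ce^{\beta D}\ \text{ for all }D,\qquad \lambda(D)\asymp\mu_D\asymp e^{\beta D}\ \text{ for }|D|\le\sqrt n .$$

**Proposition 1** (Covering). *Let $w>0$ be nonincreasing, with $w(0)=1$ and $w(r)\le Cw(r+1)$. There is $a>0$ such that, with $\ell=\lceil n^a\rceil$ and $r_+=\lceil\beta^{-1}\log\ell\rceil$, every code satisfies*
$$\int_{-\ell}^{r_+}w(r)\,(V_r-e^{-\mu_r})\,dr\ge-Ce^{-c\ell^2}.$$

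We first deduce Theorem 1. When $x$ is sent, the direction of the output has density $g(\langle x,y\rangle)$ with respect to $\sigma$, where
$$g(t)=e^{-nP/2}\,\mathrm E\exp(t\sqrt{nP}\,\|Z\|).$$
By Laplace's method, both $(\log g)'$ and $(\log g')'$ equal $n(\sqrt P\,u(t)+o(1))$, uniformly on $[-1,1]$.

Maximum-likelihood decoding succeeds with probability $M^{-1}\mathrm E\,g(\max_m\langle x_m,y\rangle)$. For a random code the mean of $V_r$ is $(1-\mu_r/M)^M\le e^{-\mu_r}$. Integrating by parts, the error probability $\varepsilon$ of any code satisfies
$$\varepsilon-\bar\varepsilon_n(M)\ge\Upsilon\int w(r)(V_r-e^{-\mu_r})\,dr,\qquad w(r)=\frac{g'(t_0-r/n)}{g'(t_0)},\quad\Upsilon=\frac{g'(t_0)}{nM}.$$

For $r>r_+$ the integrand is at least $-e^{-c\ell}$, and this range has length at most $2n$. For $r<-\ell$ the union bound gives $V_r-e^{-\mu_r}\ge-\mu_r^2/2$. For $t\ge t_0$, log-concavity of $\omega$ gives
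$$\big(\log(g'\Omega^2)\big)'(t)\le\frac{nt}{1-t^2}\big(\rho(t)-1+o(1)\big)\le-cn.$$
This is where we use $R_1>R_{\rm cr}$. Hence $w(r)\mu_r^2\le e^{cr}$ for $r\le0$, and Proposition 1 yields $\varepsilon\ge\bar\varepsilon_n(M)-Ce^{-c\ell}\,\Upsilon$.

The event $\cos\Theta\in[t_0-1/n,t_0]$ has probability of order $\Upsilon$, and on it $\Omega(\cos\Theta)\asymp1/M$. So $\bar\varepsilon_n(M)$, $1-\bar\varepsilon_n(M)$ and $M\bar\varepsilon_n'(M)$ are all at least $c\Upsilon$. Using concavity for the last assertion, Theorem 1 follows with a smaller $a$.

The rest of this section proves Proposition 1. We use the scales
$$d=\ell^2,\quad W=\ell^{18},\quad K_0=\ell^{19},\quad K_1=\ell^{22},\quad H=n^{1/50},\quad\tau=H^{-2},\quad\tau'=H^{-3}.$$
*Negligible* means $O(e^{-c\ell^2})$. We write $X\lesssim Y$ if $X\le\ell^CY$ up to a negligible term. Only finitely many exponents $C$ occur, and none depends on $a$. We fix $a$ so small that each such $\ell^C$ is at most $H^{1/4}$. Since $w\le e^{C\ell}$ on the range of integration, negligible errors are harmless.

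### C. Rays

A *ray* consists of an index $m$ and a unit vector $\xi\perp x_m$. Its point at depth $D$ is
$$y(D)=t\,x_m+\sqrt{1-t^2}\,\xi,\qquad t=t_0-D/n.$$
Let $\mathbf E=M^{-1}\sum_m\mathrm E_\xi$ with $\xi$ uniform, and let $\mathbf P$ be the corresponding measure on rays. For any functions $h$ and $F_m$,
$$\sum_m\mathrm E[h(D_m)F_m]=\int h(D)\,\mathbf E[F_m(y(D))]\,\lambda(D)\,dD.\tag{1}$$

Put $q_{mb}=\langle x_m,x_b\rangle-t_0^2$. Along a ray, for $|D|\le n^{0.8}$,
$$\frac{\mathrm d}{\mathrm dD}D(x,y(D))=\frac{\langle x,x_m\rangle-t\langle x,y(D)\rangle}{1-t^2}=\frac{q_{mb}}{1-t_0^2}+O(n^{-0.2}).\tag{2}$$
The first expression is bounded for every unit vector $x$. The second holds when $\|x-x_b\|\le n^{-0.45}$ and $|D_b(y(0))|\le n^{0.7}$.

Relative to $m$, call $b$ *neutral* if $|q_{mb}|\le\tau$ and *close* if $q_{mb}>\tau$. Thus $m$ is close to itself. Superscripts $\circ$ and $+$ restrict sums over codewords to the neutral and the close ones, respectively. In the count $N_r^+$, and only there, $m$ itself is omitted.

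Let $S=\sum_be^{-\beta D_b}$, so that $\mathrm ES\le Cn$. A ray is *regular* if $\log S(y(D))\le n^{0.6}$ for all $D\in[-\sqrt n,n^{0.8}]$.

**Lemma 1** (Regularity). *One can delete codewords, whose caps $\{D_m\le r_+\}$ have a union of negligible measure, so that the irregular rays of the remaining code have $\mathbf P$-measure at most $e^{-n^{0.1}}$.*

The proof is in Appendix A. From now on all sums run over the $\alpha M$ remaining codewords, where $\alpha\le1$. We keep $t_0$, $\lambda$, $\mu_r$ and the factor $M^{-1}$ unchanged. Then $\mathrm EN_r=\alpha\mu_r$, and it suffices to prove Proposition 1 with $e^{-\alpha\mu_r}$ in place of $e^{-\mu_r}$.

On a regular ray, call $b$ *present* if $|D_b(y(0))|\le n^{0.7}$ and $q_{mb}\ge-\tau'$. Otherwise call it *absent*.

**Lemma 2** (Absent codewords). *On a regular ray, for $|D|\le\sqrt n$,*
$$\sum_{b\ \rm absent}\exp\big(-\beta D_b-\tfrac\beta2|D_b|\big)\le e^{-n^{0.65}}\quad\text{at }y(D).$$
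*This remains true if each $x_b$ is displaced by at most $n^{-0.45}$. In particular, absent codewords have depth greater than $\sqrt n$.*

*Proof.* At $y(0)$, the codewords with $|D_b|>n^{0.7}$ contribute at most $S(y(0))e^{-\beta n^{0.7}/2}$. By (2), each other absent codeword loses depth at least $\tau'n^{0.8}/2=n^{0.74}/2$ between $y(0)$ and $y(n^{0.8})$. These contribute at most $S(y(n^{0.8}))e^{-\beta n^{0.74}/2}$. Passing to $y(D)$ and displacing $x_b$ changes each depth by $O(n^{0.55})$. ∎

Irregular rays and absent codewords will therefore make only negligible contributions. By (2), present codewords obey two rules as $D$ increases:

**(R)** *Close codewords get deeper. Neutral codewords move at speed $O(\tau)$.*

### D. Selecting the comparison density

Let $T_s$ be the operator that averages over points at angle $\phi$ from its argument, where $\cos\phi=1-s/(nt_0)$. These Markov operators are self-adjoint and preserve $\sigma$. One step of $T_s$ changes a depth $D=n(t_0-t)$ by
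$$h=\frac{st}{t_0}-n\sin\phi\,\sqrt{1-t^2}\,\zeta,\qquad n\sin\phi\asymp\sqrt{sn},\tag{3}$$
where $\zeta$ is a coordinate of a uniform point on $S^{n-2}$. We have $|\zeta|\le\ell/\sqrt n$ except with negligible probability.

Define the decreasing profile
$$z(D)=z_0\exp\Big(-\beta D-\tfrac\beta2\sqrt{W^2+(D-K_0)^2}\Big),$$
normalized by $\int z\lambda=1$. It satisfies $z(D)\le e^{CK_0}e^{-\beta D-\beta|D|/2}$, and $-(\log z)'\in[\beta/2,3\beta/2]$. Put
$$\Lambda_0=\sum_bz(D_b),\qquad\Lambda_1=T_{K_1}\Lambda_0,\qquad\Lambda=\tfrac23\Lambda_0+\tfrac13\Lambda_1,\qquad\Lambda^{(i)}=T_{iH/d^3}\Lambda\quad(1\le i\le d^3).$$
In each of these *fields*, the term of $b$ is an average of $z(D(x,\cdot))$ over points $x$ within $n^{-0.45}$ of $x_b$. So Lemma 2 and (R) apply to them.

Any image $\Lambda'$ of $\Lambda_0$ under such Markov operators has the form $\sum_bz'(D_b)$ and has mean $\alpha$. Its *law* $\nu'(dD)=z'(D)\lambda(D)\,dD$ is obtained from $z\lambda$ by making the steps (3). Let $\nu_0,\nu_1,\nu,\nu^{(i)}$ be the laws of the fields above. Let $\bar\nu_r$ have density $\lambda/\mu_r$ on $(-\infty,r]$. Up to negligible mass, for $|r|\le2\ell$:

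- $\bar\nu_r$ lives on $[r-\ell^2,r]$;
- $\nu_j$ lives on $[K_j/2,2K_j]$ for $j=0,1$;
- $\nu^{(i)}$ lives within $H/(2d^3)$ of $iH/d^3$.

We condition these laws on the stated intervals whenever we integrate bounded functions.

**Lemma 3** (Extrapolation). *For $|r|\le2\ell$ there are numbers $a_i$ with $\sum a_i=0$ and $\sum|a_i|\le\ell^C/H$ such that*
$$\mathcal F[f]=\int f\,d\nu-\int f\,d\bar\nu_r+\sum_ia_i\int f\,d\nu^{(i)}$$
*satisfies $|\mathcal F[f]|\le3(2H)^d\sup_{|D|\le2H}|f^{(d)}(D)|$.*

*Proof.* Let $p$ be a polynomial of degree less than $d$, and let $\|\cdot\|$ be the supremum norm on $[-H/d^3,H+H/d^3]$. Markov's inequality gives $\|p'\|\le2d^2\|p\|/H$. Hence
$$\|p\|\le2\max_i\Big|\int p\,d\nu^{(i)}\Big|,\qquad\Big|\int p\,d\nu-\int p\,d\bar\nu_r\Big|\le\frac{Cd^2K_1}H\|p\|.$$
By the Hahn–Banach theorem, there are $a_i$ of the required size for which $\mathcal F$ annihilates all such $p$. Taking $p=1$ gives $\sum a_i=0$. Taylor's theorem gives the bound. ∎

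We now define the two measures of non-randomness. Let $\psi(x)=\sqrt{1+x^2}-1$. This function is even and convex, is comparable to $\min(x^2,|x|)$, and satisfies $\psi(sx)\le s^2\psi(x)$ for $s\ge1$. Put
$$\Delta_r=\mathrm E\,\psi\big(\mu_r(\Lambda_0-\alpha)\big),\qquad\kappa_r=\sum_m\sigma\{D_m\le r,\ N_r^+\ge1\}.$$
Both increase with $r$. By Jensen's inequality, every image $\Lambda'$ has $\mathrm E\psi(\mu_r(\Lambda'-\alpha))\le\Delta_r$. Therefore, for any set $\mathcal A$,
$$\mathrm E[\mu_r\Lambda';\ \mu_r\Lambda'>2\mu_r+1]\le C\Delta_r,\qquad\mathrm E[\mu_r\Lambda';\mathcal A]\le(2\mu_r+1)\sigma(\mathcal A)+C\Delta_r.\tag{4}$$
The weights in $\Lambda$ were chosen to give a converse as well. Since $\Lambda_0-\alpha=\frac32\sum_{j\ge0}(-T_{K_1}/2)^j(\Lambda-\alpha)$, convexity gives
$$\Delta_r\le9\,\mathrm E\,\psi\big(\mu_r(\Lambda-\alpha)\big).\tag{5}$$

Finally, let $\pi_r(D)=\mathbf P\{N_r^+(y(D))\ge1\}$. By (1), $\kappa_r=\mu_r\int\pi_r\,d\bar\nu_r$. By (R), $\pi_r$ is nonincreasing on $[-\sqrt n,\sqrt n]$. Both statements hold up to negligible terms.

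**Lemma 4** (Doubling and crowding). *For $-\ell\le r\le r_++6$ we have $\Delta_{r+1}\le C\Delta_r$ and $\kappa_{r+1}\le C\kappa_r$. For $-\ell\le r\le r_++5$, up to a negligible term,*
$$\mathrm E[N_r;N_r\ge d]\le C(\kappa_r+\Delta_r).$$

*Proof.* The first bound follows from $\mu_{r+1}\le C\mu_r$.

For the second, suppose that $m$ and a close $b\ne m$ have depth at most $r+1$ at $y$. Make one step of $T_1$. A depth below $-n^{0.6}$ stays below $r$. For the other depths, the projections of the codewords on $y^\perp$ have lengths bounded below and, if there are two, a positive inner product. By (3), with probability at least $c$ both depths end up at most $r$. Sum over $m$ and use the invariance of $\sigma$.

For the third, put $e(i,r)=\mathrm E[N_r;N_r\ge i]$ and express it by (1). Consider a regular ray with $N_r\ge i$ and $N_r^+=0$ at a depth drawn from $\bar\nu_r$. At least $i-1$ neutral codewords have depth at most $r$ there. By (R), $N_{r+1/d}\ge i-1$ at any depth drawn from $\nu_0$. Using (1) and (4), for $i\ge d/2$ and up to negligible terms,
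$$e(i,r)\le\kappa_r+\mathrm E[\mu_r\Lambda_0;N_{r+1/d}\ge i-1]\le\kappa_r+C\Delta_r+\tfrac12\,e(i-1,r+1/d).$$
Here we used $\mu_r\le C\ell$. Iterate $\lfloor d/2\rfloor$ times, starting from $i=d$. ∎

### E. The comparison inequality

Draw $D$ from $\bar\nu_r$ and $D'$ from $\nu_1$, independently of each other and of the ray. Let $\mathcal G_r$ be $\mu_r$ times the measure of the event that
$$N_r^+\ge1\ \text{ at }y(D),\qquad\text{and}\qquad N_r^+=0,\quad N_r<d,\quad\mu_r\Lambda\le3\ \text{ at }y(D').\tag{6}$$

**Proposition 2** (Comparison). *For each integer $k\in[-\ell,r_+)$ and each $r\in[k,k+1]$,*
$$V_r-e^{-\alpha\mu_r}\ge c\,e^{-\mu_r}\Delta_r+c\,d^{-2}\mathcal G_r-\mathcal R_r,$$
*where $\mathcal R_r\ge0$ and $\int_k^{k+1}\mathcal R_r\,dr\lesssim H^{-1}(\Delta_k+\kappa_k)$.*

*Proof.* Write $\mu=\mu_r$ and $N=N_r$.

*Step 1: Interpolation.* Let $\chi$ be $\min(x,3d/2)$ convolved with $d$ uniform densities on $[-\frac12,\frac12]$. Then $\chi(x)=x$ for $x\le d$, and $\chi$ is constant for $x\ge2d$. Also $0\le\chi'\le1$, and $|\chi^{(i)}|\le2^i$ for $1\le i\le d$. Put
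$$U=\sum_ia_i\,\chi(\mu\Lambda^{(i)}),\qquad G(\theta)=\mathrm E\big[\theta^Ne^{-\theta(\mu\Lambda+U)}\big],\quad0\le\theta\le1.$$
Then $|U|\le1$ and $G(0)=V_r$.

By (4), $\mathrm E|U-\sum_ia_i\mu\Lambda^{(i)}|\lesssim\Delta_r/H$, and so $|\mathrm EU|\lesssim\Delta_r/H$. Since $U=\sum a_i(\chi(\mu\Lambda^{(i)})-\alpha\mu)$, we also have $\mathrm EU^2\lesssim\Delta_r/H^2$. Set $X=\mu(\Lambda-\alpha)$. The inequalities $e^{-x}\ge1-x+c\psi(x)$ and $\psi(X)\le2\psi(X+U)+U^2$, together with (5), give
$$G(1)\ge e^{-\alpha\mu}+c\,e^{-\mu}\Delta_r-\ell^C\Delta_r/H\tag{7}$$
up to a negligible term.

On a ray from $m$, let $\Xi=\theta^{N-\mathbb 1\{D_m\le r\}}e^{-\theta(\mu\Lambda+U)}$. Differentiating $G$ and applying (1),
$$-G'(\theta)=\mathrm E\big[\big((\mu\Lambda+U)\theta^N-N\theta^{N-1}\big)e^{-\theta(\mu\Lambda+U)}\big]=\mu\,\mathbf E\,\mathcal F[\Xi]+O(\ell^C\Delta_r/H),\tag{8}$$
again up to a negligible term.

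*Step 2: The smooth part.* Define
$$F=\theta^{N^\circ},\qquad\Phi=e^{-\theta(\mu\Lambda^\circ+U^\circ)},\qquad B=\theta^{N^+}e^{-\theta\mu\Lambda^+},$$
where $U^\circ=\sum a_i\chi(\mu\Lambda^{(i)\circ})$. The sharp cap boundaries in $F$ are troublesome when neutral codewords cluster, so we introduce a substitute.

Form a random set $\mathcal J$ by including each neutral $b$ independently with probability
$$p_b=\big(1+e^{\ell^2(D_b-r-1)}\big)^{-1}.$$
Call $\mathcal J$ *admissible* if it has at most $d$ members, they are pairwise neutral, and all have $|D_b|\le2n^{0.7}$. Put
$$\tilde F=\mathrm E_{\mathcal J}\big[\theta^{\#\{b\in\mathcal J:\,D_b\le r\}};\ \mathcal J\text{ admissible}\big].$$

**Lemma 5** (Smoothness). *For $|D|\le\sqrt n$, the $d$-th derivative of $D\mapsto\mathbf E[(\tilde F\Phi)(y(D))]$ has modulus at most $(\ell^C\tau)^d$. On a regular ray, $|\mathrm d\Phi/\mathrm dD|\le\ell^C\tau$ in the same range.*

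The proof is in Appendix B. By Lemma 3, $\mathbf E\mathcal F[\tilde F\Phi]$ is negligible. So in (8) we may replace $\Xi$ by $\Xi-\tilde F\Phi$.

*Step 3: A bound on each ray.* Let $\mathcal B$ be the set of points at which at least one of the following holds:

- $N_{k+4}\ge d$;
- two codewords of depth at most $k+4$ are not neutral to each other;
- $S>e^{\ell^2/2}$.

Put
$$\mathsf m=\min\Big\{1,\ \mu_{k+1}\Big(\Lambda^++\sum_i\Lambda^{(i)+}\Big)\Big\},\qquad\mathsf b=\mathbb 1_{\mathcal B}+\mathsf m.$$
Work on a regular ray, discard its absent codewords, and ignore negligible terms. By (R), $B$ is nondecreasing and $\mathsf m$ is nonincreasing in the depth. Moreover,
$$\Xi=F\Phi B+O(\ell^C\mathsf m/H).$$

Fix $D\in[r-\ell^2,r]$ and suppose $y(D)\notin\mathcal B$. Neutral codewords move by $o(1)$ over $[D,2H]$. Throughout that range, except with negligible probability, $\mathcal J$ contains every neutral codeword of depth at most $r$. It also contains none whose depth at $y(D)$ exceeds $r+3$, because the sum of their $p_b$ is at most $e^{-\ell^2}e^{\beta(r+3)}S(y(D))$. So $\mathcal J$ is admissible and $\tilde F=F$. In addition $N^+=0$, so that $1-B\le\mathsf m(D)$.

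Whether or not $y(D)\in\mathcal B$, it follows that $|\Xi-\tilde F\Phi|\le C\mathsf b(D)$ on $[D,2H]$. The terms of $\mathcal F$ that contain the $a_i$ therefore contribute $O(\ell^C\mathsf b(D)/H)$.

For the other two terms, take $D'$ in the support of $\nu$ and write $[X]=X(D')-X(D)$. Then
$$[F\Phi B-\tilde F\Phi]=(F\Phi)(D')\,[B]+(B(D)-1)[F\Phi]+[(F-\tilde F)\Phi].\tag{9}$$
The first term on the right is nonnegative. On the event (6) we have $B(D)\le\theta B(D')$, so this term is at least $e^{-4}\theta^d(1-\theta)$. As $\nu\ge\nu_1/3$, integrating over $\theta$, the depths and the rays gives the gain $cd^{-2}\mathcal G_r$. The other two terms in (9) are bounded in modulus by
$$C\,\mathsf b(D)\big(|[F]|+|[\tilde F]|+\ell^C/H\big).$$

*Step 4: Averaging over $r$.* With absent codewords discarded, $F$ and $\tilde F$ are functions of the variables $D_b-r$, take values in $[0,1]$, and are nondecreasing in each variable. For $\tilde F$ this holds because subsets of admissible sets are admissible.

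Between $D$ and $D'$ the neutral depths move by at most $\delta=CK_1\tau$. Thus $|[F]|\le F_{r-\delta}(D)-F_{r+\delta}(D)$, and the integral of the right side over $r$ is at most $2\delta$. The same holds for $\tilde F$. The function $\mathsf b$ does not depend on $r$, and $\mu_r\bar\nu_r$ has density at most $2\lambda$. So the errors of Step 3, integrated over $r\in[k,k+1]$, are
$$\lesssim H^{-1}\sum_m\mathrm E[\mathsf b;\ D_m\le k+1].\tag{10}$$

*Step 5: The size of the error.* The set $\{S>e^{\ell^2/2}\}$ has negligible measure. By (1) and Lemma 2, so does the set on which a pair with $q_{mb}<-\tau$ has both depths at most $k+4$. Hence the part $\mathbb 1_{\mathcal B}$ of the sum in (10) is
$$\mathrm E[N_{k+1};\mathcal B]\lesssim\mathrm E[N_{k+4};N_{k+4}\ge d]+\kappa_{k+4}.$$

For the part $\mathsf m$, the set $\{N_{k+1}\ge d\}$ contributes at most $\mathrm E[N_{k+1};N_{k+1}\ge d]$. Off that set, exchange the sums over $m$ and $b$. Each of the $d^3+1$ fields in $\mathsf m$, with law $\nu'$, contributes at most
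$$d\,\mu_{k+1}\Big(\int\pi_{k+1}\,d\nu'+\nu'(-\infty,k+1]\Big)\lesssim\kappa_{k+1}.$$
The second term accounts for $b=m$ and is negligible. The first is bounded using the monotonicity of $\pi_{k+1}$.

By Lemma 4, (10) is $\lesssim H^{-1}(\Delta_k+\kappa_k)$. Combining this with (7), (8) and $V_r=G(1)-\int_0^1G'$ proves the proposition. ∎

### F. Close pairs are controlled by the gain

Proposition 2 has $\kappa$ in its error but $\mathcal G$ in its gain. We now relate the two. The tool is a finite difference that detects close codewords and almost annihilates those that barely move.

Let $T=T_{\ell H^2}$. Let $\mathsf S$ be the corresponding step (3), conditioned on $|\zeta|\le\ell/\sqrt n$ and acting on functions of the depth.

**Lemma 6** (Differencing). *There is a polynomial $A$ with $A(1)=0$, degree at most $2d^5$, and coefficients of total modulus at most $4d$, with the following property. On a regular ray, let $b$ be present, let $\|x-x_b\|\le n^{-0.45}$, and put $f(D)=z(D(x,y(D)))$. Then on $[0,2K_0]$,*
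$$A(\mathsf S)f\ge\tfrac12f\ \text{ if $b$ is close},\qquad A(\mathsf S)f\ge-e^{-d}f\ \text{ otherwise}.$$

The proof is in Appendix C.

**Proposition 3** (Close pairs). *For $-\ell\le r\le0$ we have $\kappa_r\lesssim\mathcal G_r+\Delta_r$.*

*Proof.* Write $\mu=\mu_r\le1$, and ignore negligible terms. By (6) and (1),
$$\kappa_r\le\mathcal G_r+\mu\int\pi_r\,d\nu_1+\mathrm E[\mu\Lambda_1;\ N_r\ge d\text{ or }\mu\Lambda>3].$$
By (4) and Lemma 4, the last term is at most $C\Delta_r+C\kappa_r/d$. Its second part can be absorbed on the left. It remains to show that $\mu\int\pi_r\,d\nu_1\lesssim\Delta_r$. We split the close codewords according to the size of $q_{mb}$.

Suppose first that a codeword with $q_{mb}>1/K_0$ has depth at most $r$ at a point $y(D')$ with $D'\ge K_1/2$. By (2), it has depth at most $-c\ell^3$ at every $y(D)$ with $0\le D\le2K_0$. By (1) and (4), such codewords contribute at most
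$$\mathrm E[\mu\Lambda_0;\ N_{-c\ell^3}\ge1]\le3\mu_{-c\ell^3}+C\Delta_r\lesssim\Delta_r.$$

Now consider the pairs with $\tau<q_{mb}\le1/K_0$, and call them *weak*. The set $\{\mu\Lambda_1>3\}$ contributes at most $C\Delta_r$. Off that set, exchange the roles of $m$ and $b$. The contribution is at most
$$\mu\int\mathbf E\big[\min\{3,\mu\Lambda_1^{\rm weak}\}\big]\,d\bar\nu_r\le C\mu\int\mathbf E\big[\min\{1,\mu\Lambda_1^+\}\big]\,d\nu_0.\tag{11}$$
The inequality holds because a weak codeword moves by $O(1)$ between the supports of $\bar\nu_r$ and $\nu_0$.

On a regular ray put $L(D)=\mu\Lambda_1(y(D))$. Suppose $L(D)\le3$ at some $D\in[0,2K_0]$. By (2), present codewords lose depth at speed $O(\tau')$ at most. So $L\le4$ at all depths that $A(\mathsf S)$ can reach from $D$. Summing Lemma 6 over the present codewords, we obtain in all cases
$$\tfrac12\min\{1,\mu\Lambda_1^+\}\le A(\mathsf S)\min\{L,4\}+Cd\,\mathbb 1\{L>3\}.$$

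Apply $\mu\,\mathbf E\int d\nu_0$ to both sides. By (4), the last term gives at most $Cd\,\Delta_r$. By (1), the first gives
$$\mathrm E\big[\mu A(T)\Lambda_0\cdot\min\{\mu\Lambda_1,4\}\big]=\mathrm E\big[A(T)\big(\mu(\Lambda_0-\alpha)\big)\cdot\big(\min\{\mu\Lambda_1,4\}-\alpha\mu\big)\big],$$
where we used $A(1)=0$ to center both factors. Since $|x|\min\{|x'|,4\}\le C(\psi(x)+\psi(x'))$, this is at most $Cd\,\Delta_r$. Hence (11) is $\lesssim\Delta_r$. ∎

### G. Absorbing the error

Put
$$\Sigma=\sum_{k=-\ell}^{-1}w(k)(\Delta_k+\kappa_k).$$
Multiply Proposition 2 by $w(r)$ and integrate. By Proposition 3, the gains from $r\le0$ total at least $\ell^{-C}\Sigma$, up to a negligible term. The gains from $r>0$ are nonnegative.

The errors from $k<0$ are $\lesssim\Sigma/H$. For $0\le k<r_+$ we have $w(k)\le1$, and Lemma 4 gives
$$\Delta_k+\kappa_k\le C^{r_+}(\Delta_{-1}+\kappa_{-1})\le\ell^C\Sigma.$$
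So these errors are also $\lesssim\Sigma/H$. Up to a negligible term, we conclude that
$$\int_{-\ell}^{r_+}w(r)(V_r-e^{-\alpha\mu_r})\,dr\ge\big(\ell^{-C}-\ell^C/H\big)\Sigma\ge0.$$
This proves Proposition 1, and with it Theorem 1. ∎

## Appendix A: Proof of Lemma 1

Compute $S$ from the original code; deletion only decreases it. The function $\log S$ is $\beta n$-Lipschitz on the sphere. Hence $\log S(y(D))$ is $\beta n$-Lipschitz in $\xi$ and $C$-Lipschitz in $D$ for $|D|\le2n^{0.8}$. Let $A_m(D)$ be its mean over $\xi$. By Lévy's concentration inequality, it deviates from this mean by more than $n^{0.6}/10$ with probability at most $2e^{-cn^{0.2}}$.

Delete $m$ if $A_m(D)>n^{0.6}/2$ for some $D\in[-\sqrt n,n^{0.8}]$. For the remaining $m$, a union bound over integer $D$ gives the claim about irregular rays.

For a deleted $m$, there is an integer $s\in[n^{0.55},n^{0.8}]$ such that $A_m\ge0.4\,n^{0.6}$ within distance $n^{0.55}$ of $s$. Start from a uniform point of the cap $\{D_m\le r_+\}$ and make one step of $T_s$. By (3), the new depth lies within $n^{0.55}$ of $s$, except with probability $e^{-cn^{0.2}}$. By symmetry, the new direction $\xi$ is uniform and independent of the depth. So, except with probability $Ce^{-cn^{0.2}}$, the new point lies in
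$$\mathcal E=\{\log S>0.3\,n^{0.6}\}.$$

It follows that all but a fraction $Ce^{-cn^{0.2}}$ of the cap lies in $\{T_s\mathbb 1_{\mathcal E}\ge\frac12\}$. The union of these sets over $s$ has measure at most $2n\sigma(\mathcal E)\le Cn^2e^{-0.3n^{0.6}}$. The leftover parts of all the deleted caps have total measure at most $C\mu_{r_+}e^{-cn^{0.2}}$. ∎

## Appendix B: Proof of Lemma 5

Fix $m$ and a set $\mathcal J$ of $j\le d$ codewords that are neutral to $m$ and to each other. We vary $D_m$ while holding the depths of the members of $\mathcal J$ fixed. This keeps the discontinuous factors in $\tilde F$ constant.

Let $X$ have as columns $x_m$ and the $x_b$, $b\in\mathcal J$. Let $\mathsf G=X^{\mathsf T}X$ and $\mathbf t=X^{\mathsf T}y$, and write $t$ for the first entry of $\mathbf t$. Then
$$y=X\mathsf G^{-1}\mathbf t+\mathsf s\,\eta,\qquad\mathsf s^2=1-\mathbf t^{\mathsf T}\mathsf G^{-1}\mathbf t,$$
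where $\eta$ is uniform on the unit sphere orthogonal to the columns of $X$. Given $t$, the other entries of $\mathbf t$ have density
$$\varrho=\mathrm{const}\cdot\mathsf s^{\,n-j-3}(1-t^2)^{-(n-3)/2}.$$
Admissibility restricts these entries to a box that does not depend on $t$.

On this box, $\mathbf t=t_0\mathbf 1+O(n^{-0.3})$ entrywise. Also $\mathsf G$ differs entrywise by at most $\tau$ from $(1-t_0^2)I+t_0^2\mathbf 1\mathbf 1^{\mathsf T}$. Up to errors $O(\ell^C\tau)$, therefore,
$$\mathsf G^{-1}\mathbf t=\frac{t_0}{1+jt_0^2}\mathbf 1,\qquad\mathsf s^2=\frac{1-t_0^2}{1+jt_0^2},\qquad\mathsf G^{-1}e_1=\frac1{1-t_0^2}\Big(e_1-\frac{t_0^2}{1+jt_0^2}\mathbf 1\Big).$$
Differentiate in $t$ with $\eta$ and the other entries fixed. With errors of the same size,
$$\partial_t\log\mathsf s=-\frac{t_0}{1-t_0^2},\qquad\partial_ty=X\mathsf G^{-1}e_1+(\partial_t\log\mathsf s)(y-X\mathsf G^{-1}\mathbf t)=\frac{x_m-t_0y}{1-t_0^2}.$$
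Since $\partial_D=-n^{-1}\partial_t$, the leading terms of $\partial_D\log\varrho$ cancel, leaving $O(\ell^C\tau)$. Likewise, if $b$ is neutral to $m$, $|D_b(y)|\le2n^{0.7}$ and $\|x-x_b\|\le n^{-0.45}$, then $\partial_DD(x,y)=O(\ell^C\tau)$. For every $x$ this derivative is $O(1)$.

The function $\mathsf s^2$ is a quadratic in $t$ that is at least $c/d$. So for $2\le i\le d$, the $i$-th derivatives in $D$ of $\log\varrho$ and of all depths are at most $n(\ell^C/n)^i\le(\ell^C\tau)^i$.

We now use the Leibniz and Faà di Bruno formulas up to order $d$. Their combinatorial factors are absorbed in $\ell^{Ci}$, because $i!\le\ell^{2i}$. We have
$$|z^{(i)}|\le\ell^{Ci}z,\qquad|\partial_{D_b}^i\log(1-p_b)|\le\ell^{Ci}p_b.$$
Let $\Pi$ be the sum of $p_b$ over all neutral $b$. At a point $y$ that lies on a regular ray from $m$, Lemma 2 disposes of the absent codewords. There, for $1\le i\le d$:

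- each neutral field $\mu\Lambda'^\circ$ has $i$-th derivative at most $(1+\mu\Lambda'^\circ)(\ell^C\tau)^i$;
- $\Phi$ has $i$-th derivative at most $(\ell^C\tau)^i$, because $\chi$ is constant beyond $2d$ and $(2+x)^ie^{-x}\le(Ci)^i$ for $x\ge0$;
- $\log\Pr(\mathcal J)$ has $i$-th derivative at most $(1+\Pi)(\ell^C\tau)^i$.

At other points the same bounds hold with $\tau$ replaced by $1$. The case $\mathcal J=\emptyset$, $i=1$ is the second assertion of the lemma.

The contribution of $\mathcal J$ to $\mathrm E_\xi[\tilde F\Phi]$ is the integral, over the box and over $\eta$, of $\varrho\,\Pr(\mathcal J)\,\Phi$ times a factor in $[0,1]$ that does not depend on $D$. At points on regular rays, the $d$-th derivative of the integrand is at most $\varrho\Pr(\mathcal J)(1+\Pi)^d(\ell^C\tau)^d$. Return to the variable $\xi$ and sum over $\mathcal J$. The Chernoff bound gives
$$(1+\Pi)^d\Pr\{|\mathcal J|\le d\}\le(Cd)^d.$$
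Irregular rays add at most $\ell^{Cd}e^{-n^{0.1}}\le\tau^d$. ∎

## Appendix C: Proof of Lemma 6

We need a zero of order $d$ at $1$ together with small coefficients. Polynomials of this kind are studied in [20]; the following explicit one also has the positivity that we require. Partial fractions give
$$\prod_{k=1}^d\frac{1-X}{1-(1-k^{-2})X}=1-\sum_{k=1}^dc_k\frac{k^{-2}X}{1-(1-k^{-2})X},\qquad c_k=\prod_{j\ne k}\frac{j^2}{j^2-k^2}.$$
Here $|c_k|=2\,d!^2/((d-k)!\,(d+k)!)\le2$. So the coefficients of this power series have total modulus at most $2d+1$.

The series $\prod_k(1-(1-k^{-2})X)^{-1}$ has nonnegative coefficients with sum $d!^2$. Those beyond degree $d^5$ sum to at most $d!^2\,d\,e^{-d^2}\le2^{-d}$. Let $\mathsf Q$ be its truncation at degree $d^5$, and put $A=(1-X)^d\mathsf Q$. Then $A(0)=1$, and $A$ has the stated degree and size.

Put $s=\ell H^2$ and $q=q_{mb}$. Each step $h$ lies in $[s/2,2s]$, and all depths reached lie in $[0,\ell^{12}H^2]$. There are three cases.

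*Case $q>\tau$.* By (2), $\mathsf S^if\le e^{-c\ell}f$ for $i\ge1$. Hence $A(\mathsf S)f\ge(1-4de^{-c\ell})f\ge f/2$.

*Case $|q|\le\tau'$.* The functions $f$ and $h$ extend analytically in $D$. On the complex disc of radius $1/\tau'$ about a real point $D_0$ in our range, $|f|\le Cf(D_0)$. Shrink the radius by $1/(2d\tau')$ at each application of $1-\mathsf S$. By Cauchy's estimate, each application multiplies the supremum by at most $Csd\tau'=C\ell^3/H$. Since $f$ varies by a bounded factor over our range and $\mathsf Q(1)\le\ell^{4d}$, we get
$$|A(\mathsf S)f|\le C(C\ell^7/H)^df\le e^{-d}f.$$

*Case $\tau'<q\le\tau$.* As $\mathsf Q$ has nonnegative coefficients, it suffices to show that $(1-\mathsf S)^df(D_0)>0$ at each real $D_0$ in our range. Let $v=-(\log f)'(D_0)\asymp q$, and work on the disc of radius $\ell^6/q$ about $D_0$.

On this disc, $D(x,y(D))$ has derivative $O(q)$ and second derivative $O(1/n)$. In the strip $|\mathrm{Im}\,D|\le W/2$ we have $(\log z)''=O(1/W)$. Hence $(\log f)''=O(q^2/W)$ on the disc, and
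$$f(D)=f(D_0)\,e^{-v(D-D_0)}\,\gamma(D),\qquad\gamma=1+O(\ell^{-6}).$$
Also $h=h_0+O(s\ell^6/(qn))$ on the disc, where $h_0$ is the step from $D_0$ with the same $\zeta$. Put $\mathfrak m=1-\mathrm Ee^{-vh_0}$, so that $\mathfrak m\ge cqs/\ell$. For any bounded analytic $\gamma$,
$$(1-\mathsf S)(e^{-vD}\gamma)=\mathfrak m\,e^{-vD}\tilde\gamma,\qquad\tilde\gamma-\gamma=\mathfrak m^{-1}\,\mathrm E\big[e^{-vh_0}\gamma(D)-e^{-vh}\gamma(D+h)\big].$$
Shrink the radius by $\ell^6/(2dq)$. Cauchy's estimate then gives $|\tilde\gamma-\gamma|\le C\ell^{-3}\sup|\gamma|$. After $d=\ell^2$ applications,
$$(1-\mathsf S)^df(D_0)=\mathfrak m^df(D_0)\big(1+O(1/\ell)\big)>0.\qquad∎$$

## Appendix D: Proof of Corollaries 1 and 2

By Theorems 1 and 2, it suffices to expand $\bar\varepsilon_n$. The variable $\cos\Theta$ has density $g\omega$. Laplace's method gives complete expansions in $1/n$ with smooth coefficients, uniformly on compact subsets of $(0,1)$. They begin with
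$$\Omega(t)\sim\frac{(1-t^2)^{(n-1)/2}}{t\sqrt{2\pi n}},\qquad g(t)\omega(t)\sim\sqrt{\frac n{\pi(1+u(t)^2)}}\;\frac{e^{-nE(t)}}{(1-t^2)^{3/2}}.$$
Also $E'(t)=-\rho(t)\,t/(1-t^2)$.

*Fixed rate.* We have $\bar\varepsilon_n(M)=\int g\omega\,(1-(1-\Omega)^{M-1})\,dt$. Since $0<\rho(t_R)<1$, the range $|t-t_R|>n^{-1}\log^2n$ contributes a fraction smaller than any power of $n$. On the remaining range, replace $(1-\Omega)^{M-1}$ by $e^{-M\Omega}$, with exponentially small error, and substitute $v=M\Omega(t)$.

Then $n(t-t_R)$ is a series in $1/n$ whose coefficients are polynomials in $\log(v\sqrt n)$. The integrand becomes a factor independent of $v$, times $v^{-\rho-1}(1-e^{-v})$, times a series of the same kind. Integrate term by term. The leading integral is $\Gamma(1-\rho)/\rho$, which gives Corollary 1.

*Fixed error probability.* Let $X$ be an independent standard exponential variable. Up to an exponentially small error,
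$$\bar\varepsilon_n(M)=\Pr\{\log X-\log\Omega(\cos\Theta)<\log M\}.$$
The function $E$ has a nondegenerate minimum, equal to $0$, at $t_{\mathsf C}$. Taylor expansion there shows that the distribution function of
$$\frac{\log X-\log\Omega(\cos\Theta)-n\mathsf C-\frac12\log n}{\sqrt{n\mathsf V}}$$
has an Edgeworth expansion to all orders in $n^{-1/2}$, with standard normal leading term. Inverting this expansion gives Corollary 2. ∎

## Appendix E: Proof of Theorem 2

Let $v_1,\dots,v_M$ be an optimal code with $\|v_m\|^2\le nP$. Let $\varphi_v$ be the $N(v,I)$ density and $\mathcal V_m$ the Voronoi cell of $v_m$. Call $m$ *interior* if $\|v_m\|^2<nP$. We show that at most a fraction $e^{-n^{1/3}}$ of the codewords are interior. The theorem then follows by applying Theorem 1 to the other codewords and using the concavity of $\bar\varepsilon_n$.

Put $G_m=\int(\varphi_{v_m}-\max_{b\ne m}\varphi_{v_b})_+$. By optimality, no other admissible point added to the code without $v_m$ increases $\int\max_b\varphi_{v_b}$ by more than $G_m$. Adding all the points of a good spherical code of size $M'$ shows that $M'(1-\bar\varepsilon_n(M'))\le M+M'G_m$. Thus
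$$\int_{\mathcal V_m}\varphi_{v_m}\ge G_m\ge1-\bar\varepsilon_n(M')-M/M'.\tag{12}$$
An interior codeword can be moved slightly in any direction with the decoder held fixed. So it satisfies
$$\mathrm E[Z;\ v_m+Z\in\mathcal V_m]=0.\tag{13}$$

*Fixed rate.* Take $M'=\lceil e^{nR'}\rceil$ with $R<R'<\mathsf C$. By (12), $G_m\ge1-e^{-cn}$. Hence all squared distances between codewords are at least $c_1n$, for some $c_1\in(0,P)$.

If $\|v_m\|^2>n(P-c_1)$, then for every $b\ne m$,
$$2\langle v_b-v_m,v_m\rangle=\|v_b\|^2-\|v_m\|^2-\|v_b-v_m\|^2<0.$$
Every line parallel to $v_m$ then meets $\mathcal V_m$ in a half-line pointing in the direction of $v_m$. This is incompatible with (13). So interior codewords have energy at most $n(P-c_1)$.

Shannon's sphere-packing bound [5] holds, on the exponential scale, under the maximal-power constraint. Its exponent is continuous in the rate, and strictly increasing in the power where it is positive. If $Me^{-\delta n}$ codewords were interior, for a small enough fixed $\delta>0$, their errors alone would exceed $M\bar\varepsilon_n(M)$. This contradicts optimality.

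*Fixed error probability.* Take $M'=nM$. By (12) and Appendix D, every codeword is decoded correctly with probability at least $1-\bar\varepsilon_n(M)-o(1)$, where
$$1-\bar\varepsilon_n(M)=Q\big((\log M-n\mathsf C)/\sqrt{n\mathsf V}\big)+o(1).$$
Let $\varphi^*$ be the $N(0,(1+P)I)$ density. All but a fraction $e^{-n^{1/3}}$ of the cells satisfy $\int_{\mathcal V_m}\varphi^*\le e^{n^{1/3}}/M$. Fix such an $m$ and put $e_m=nP-\|v_m\|^2$. Then
$$\imath=\log\frac{\varphi_{v_m}}{\varphi^*}(v_m+Z)=n\mathsf C+\frac{P(n-\|Z\|^2)+2\langle v_m,Z\rangle-e_m}{2(1+P)}.$$
Let $\mathcal A=\{\imath\ge\log M-2n^{1/3}\}$. Correct decoding outside $\mathcal A$ has probability at most $e^{-n^{1/3}}$. So $\Pr(\mathcal A)\ge1-\bar\varepsilon_n(M)-o(1)$.

By the central limit theorem, this forces $e_m=o(\sqrt n)$ and $\Pr(\mathcal A)=1-\bar\varepsilon_n(M)+o(1)$. Hence $\mathcal A$ and the event of correct decoding differ by probability $o(1)$. The variables $\imath$ and $\langle v_m,Z\rangle$, once standardized, are asymptotically jointly normal with positive correlation. It follows that
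$$\mathrm E\big[\langle v_m,Z\rangle/\|v_m\|;\ v_m+Z\in\mathcal V_m\big]\ge c.$$
By (13), $m$ is not interior. ∎
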